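\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\Gh}{\widehat{G}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Dynamic Ellipsoidal Rounding and Applications to\\
Partially Dynamic Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \emph{partially dynamic linear programming}, the constraints of a polytope
\[
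P=\{x\in[-R,R]^d : a_i^\top x\le b_i \text{ for all } i\in I\}
\]
are only inserted or only deleted, and there are $n$ of them in total. After
each update we must either report that $P$ is empty or hold a point that
violates no constraint by more than $\delta$. We solve both versions against an
adaptive adversary in total time $\Ot(nd+d^{\omega+1})$, with polylogarithmic
dependence on $R/\delta$. No sign pattern or graph structure is assumed. For
dense constraints and $n\ge d^{\omega}$ the bound is nearly linear in the input
size. To our knowledge it is the first such bound for general linear programs
in unbounded dimension; cutting plane methods take $\Ot(nd^2)$ time for
insertions. A $(1-\eps)$-approximate optimum can be maintained at an extra
factor of $1/\eps$, which is necessary under the Orthogonal Vectors Hypothesis.

The main ingredient is a data structure that maintains an $O(d)$-ellipsoidal
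rounding of a shrinking or growing polytope in the same total time. It tracks
the minimizer of a log-determinant potential over $\Ot(d)$ rounds. Because the
potential is monotone under updates, any $\ell$ consecutive rounds move the
ellipsoid by only about $\sqrt{\ell}$, and this lets us read each constraint
only polylogarithmically often on average.
\end{abstract}

\tableofcontents

\section{Introduction}

Linear programs often change one constraint at a time. A linear classifier must
agree with a growing sample, a separation routine keeps adding cuts, or
requirements are dropped from an infeasible system until it has a solution. We
ask whether a whole sequence of such updates can be processed in about the time
needed to read it.

Formally, fix $R\ge2$ and $\delta\in(0,1)$, and let
\begin{equation}\label{eq:lp}
P=\{x\in[-R,R]^d : a_i^\top x\le b_i \text{ for all } i\in I\},
\qquad \|a_i\|_2\le R,\quad |b_i|\le R .
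\end{equation}
A point is \emph{$\delta$-feasible} if it violates every inequality, including
those of the box, by at most $\delta$. In the \emph{incremental} setting $I$
starts empty and receives $n$ insertions. In the \emph{decremental} setting it
starts with $n$ constraints, which are then deleted. The \emph{feasibility
problem} asks us, after every update, either to report correctly that
$P=\emptyset$ or to hold an explicit $\delta$-feasible point. Adding the
constraint $c^\top x\ge\theta$ turns this into \emph{thresholded} linear
programming, where one detects the moment at which the optimum crosses
$\theta$. The regime to keep in mind is the \emph{tall} one, $n\gg d$.

\subsection{Static and Dynamic Linear Programming}

A static linear program can be solved to high accuracy in time
$\Ot(nd+d^{2.5})$ \cite{BLSS20,BLL21}, which is nearly linear for tall dense
inputs. These algorithms use all constraints from the start.

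Dynamic linear programming has been studied since the early 1980s in very low
dimension \cite{OvL81,Epp91,Mat93}. In high dimension, near-optimal partially
dynamic algorithms are known for special classes. Bhattacharya, Kiss and
Saranurak \cite{BKS23} handle packing and covering programs in
$\Ot(\eps^{-3})$ amortized time per entry update. They note that the existing
dynamic algorithms for general programs handle only a very small number of
variables. Dynamic interior point methods solve thresholded minimum-cost flow
\cite{BLS23}, now in almost-linear total time in both directions
\cite{CKL24,BCK24}. Approximate least-squares regression under adaptive row
insertions takes $\Ot(d)$ amortized time on sufficiently tall inputs
\cite{JPW23}.

For the general problem \eqref{eq:lp}, the best bound we know comes from cutting
plane methods \cite{Vai96,JLSW20}. Under insertions, one keeps the current query
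point until some constraint cuts it off. There are $\Ot(d)$ query points, but
each has to be checked against all earlier constraints, so the total time is
$\Ot(nd^2)$ for $n\ge d$. Clarkson's sampling method \cite{Cla95} also makes
about $d$ passes over the constraints. Deletions invalidate old cuts, and we
know of no bound below $nd^2$ for them either.

\subsection{Our Results}

We remove the extra factor of $d$ in both settings. Below, $\omega$ is any
constant for which $d\times d$ matrices can be multiplied and inverted in
$O(d^\omega)$ operations, and $\Ot$ hides factors polylogarithmic in $n$, $d$,
$R$, $1/\delta$ and $1/\eps$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm for the incremental and decremental feasibility
problems with total time
\[
\Ot(nd+d^{\omega+1}).
\]
It succeeds with high probability against an adaptive adversary, and its output
changes only $\Ot(d)$ times.
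\end{theorem}

For $n\ge d^\omega$ the amortized time is $\Ot(d)$ per constraint, which is
optimal up to logarithms for dense constraints. One may take $\omega=2.372$
\cite{ADV25}, and a recent preprint allows any $\omega>9/4$ \cite{OAI26}. The
bound improves polynomially on $nd^2$ as soon as $n\ge d^{\omega-1+\Omega(1)}$.
We claim no improvement for $n$ close to $d$, and the algorithm does not exploit
sparsity.

\begin{corollary}\label{cor:opt}
Let $\|c\|_2\le R$ and $\eps\in(0,1)$. Suppose that $P\ne\emptyset$ and
$\OPT=\max_{x\in P}c^\top x\ge1$ at all times. In either setting, a
$\delta$-feasible point with $c^\top x\ge(1-\eps)\OPT$ can be maintained against
an adaptive adversary in total time $\Ot((nd+d^{\omega+1})/\eps)$.
\end{corollary}

Appendix~\ref{sec:lower} shows that, under the Orthogonal Vectors Hypothesis, the
factor $1/\eps$ cannot be improved polynomially, and Theorem~\ref{thm:main}
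cannot be extended to interleaved insertions and deletions.

Both results follow from a geometric data structure. Let $\B$ be the Euclidean
unit ball.

\begin{theorem}\label{thm:round}
Let $Q=\{x\in[-R,R]^d: a_i^\top x\le b_i \text{ for all } i\in I\}$, where
$\|a_i\|_2\le1\le b_i\le R$. Suppose that $I$ starts empty and undergoes at most
$n$ insertions followed by at most $n$ deletions, all chosen adaptively. With
high probability, we can maintain $z\in\R^d$ and $E\in\R^{d\times d}$ with
\[
z+E\B\ \subseteq\ Q\ \subseteq\ z+120d\cdot E\B
\]
after every update, in total time $\Ot(nd+d^{\omega+1})$. The pair $(z,E)$
changes $\Ot(d)$ times.
\end{theorem}

The ratio $O(d)$ is the best possible, as the simplex shows. Related streaming
algorithms round the convex hull of a growing point set \cite{MMO24}. Our
polytope is given by inequalities instead. The importance of an inequality then
depends on its slack at the center, and all slacks change whenever the center
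moves.

\section{Preliminaries}

\subsection{Notation and Model}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of
a matrix. For a vector $h$ and a symmetric matrix $D$ we set
$\|(h,D)\|^2=\|h\|^2+\|D\|_F^2$. Logarithms are natural unless a base is shown.

We count operations on real numbers. Elementary functions and random sampling
take unit time, and we do not bound bit complexity. An \emph{adaptive adversary}
sees all earlier outputs but not the internal state. \emph{With high
probability} (whp) means with failure probability $(nR)^{-C}$, for a constant
$C$ of our choice.

We use matrix exponentials and polar decompositions of $d\times d$ matrices. The
main text treats them as exact operations of cost $\Ot(d^\omega)$.
Appendix~\ref{sec:deferred} explains why computing them approximately suffices.

\subsection{Sketching and Sampling}

\begin{lemma}[Johnson--Lindenstrauss \cite{JL84}]\label{lem:jl}
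Let $\alpha,q\in(0,1/2)$, and let $S$ have $k=O(\alpha^{-2}\log(1/q))$ rows with
independent $\mathcal N(0,1/k)$ entries. For every fixed $y$, with probability
at least $1-q$ we have $e^{-\alpha}\|y\|\le\|Sy\|\le e^{\alpha}\|y\|$.
\end{lemma}

The next two lemmas are variants of standard tools, and we prove them in
Appendix~\ref{sec:deferred}. In the first, it is important that each summand is
capped at $1$.

\begin{lemma}[Heavy hitters]\label{lem:hh}
There is a data structure that stores $u_1,\dots,u_n\in\R^d$, is initialized in
time $\Ot(nd)$, and replaces any $u_i$ in time $\Ot(d)$. The operation
$\textsc{Query}(h)$ returns the set $\{i:|u_i^\top h|\ge1\}$ in time
\[
\Ot(d)\cdot\Big(1+\sum_i\min\{1,(u_i^\top h)^2\}\Big).
\]
These guarantees hold whp over $\poly(nR)$ adaptively chosen operations.
\end{lemma}

\begin{lemma}[Mean estimation]\label{lem:mean}
Let $Y$ be a random vector with $\mathbb E\|Y\|^2\le V$, and let $\alpha>0$. Form
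$O(\log(nR))$ independent averages, each of $O(1+V/\alpha^2)$ copies of $Y$.
From their pairwise distances we can select one that is whp within $\alpha$ of
$\mathbb EY$.
\end{lemma}

\section{Overview}

\subsection{A Monotone Potential}

We represent an ellipsoid by a pair $(x,E)$. Constraint $i$ has slack
$s_i=b_i-a_i^\top x$, and the ellipsoid satisfies it exactly when
$\sigma_i=\|E^\top a_i\|^2/s_i^2\le1$. We keep $(x,E)$ near the minimizer of
\[
-\log\det(EE^\top)+\sum_i\Big(\frac{\sigma_i^p}{p}+w\sigma_i-w\log s_i\Big),
\qquad p\approx\log n,\quad w\approx d/n .
\]
The first two terms form a soft version of the largest inscribed ellipsoid,
which drives the cutting plane method of \cite{TKE88}. Minimizing over $E$ gives
a relative of the Lewis weight barrier of Lee and Sidford \cite{LS19}. The terms
with weight $w$, similar to those in Vaidya's hybrid barrier \cite{Vai96}, make
the potential sensitive to every constraint.

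Once a constant is added to each summand, insertions only raise this function
and deletions only lower it. Its minimum stays in a range of length $\Ot(d)$. We
leave the ellipsoid alone until the updates have changed its potential by an
inverse polylogarithmic amount, and then take a few gradient steps. This gives
$\Ot(d)$ rounds. Exact gradients are too expensive, since even one pass over the
constraints per round would cost $\Ot(nd^2)$.

\subsection{Stability and Its Uses}

Each round moves the ellipsoid by $O(1)$ in a local norm, so the triangle
inequality allows a squared distance of about $\ell^2$ over $\ell$ rounds.
Monotonicity gives $\Ot(\ell)$. Indeed, both endpoints are within $O(\ell)$ of
optimal for the \emph{same} convex function, namely the one with the looser
constraints. Comparing them with their midpoint bounds their squared distance
(Lemma~\ref{lem:window}). We use this bound twice.

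\paragraph{Weights.}
In $\ell$ rounds, only $\Ot(\ell n/d)$ constraints see a noticeable change in
$\log s_i$ or $\sigma_i$. Heavy hitters find these constraints at a cost of
$\Ot(d)$ each. Summing over all dyadic windows of rounds gives $\Ot(nd)$.

\paragraph{Gradients.}
The change of the gradient over $\ell$ rounds can be estimated from $\Ot(\ell d)$
sampled constraints, in time $\Ot(\ell d^\omega)$. Any gradient is a sum of
logarithmically many dyadic changes, so the total is $\Ot(d^{\omega+1})$. Each
gradient is written in the coordinates of its own ellipsoid, and we pass between
these coordinates by rotations. Hence an old error is never amplified when the
ellipsoid changes shape.

\paragraph{Earlier techniques.}
Liu, Peng, Tang, Weng and Yang \cite{LPT25} maintain leverage score overestimates
of a decremental matrix. They use a determinant to bound the number of batches by
$\Ot(d)$, and run heavy hitters on dyadic windows of batches. We use the same
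scheme, with the potential above in place of the determinant of a Gram matrix and
the midpoint inequality in place of their telescoping sum of inverse Gram
matrices. Related bounds on total leverage appear in \cite{CMP20,GKP26}. Hiding a
sketch behind a check of its candidates is also from earlier work
\cite{FMP18,LPT25}, and so is redrawing a sketch whenever the output changes
\cite{JPW23}. Estimating differences of gradients is a standard form of variance
reduction \cite{FLLZ18}. The convexity in $E$ is geodesic convexity of positive
definite matrices, as in \cite{Wie12}.

\section{Tracking the Ellipsoid Potential}\label{sec:track}

This section gives the outer algorithm for Theorem~\ref{thm:round}, assuming
access to gradient estimates. Section~\ref{sec:ds} supplies the estimates.

\subsection{Potential Function Setup}

We count the $2d$ box inequalities among the $n$ rows, so $n\ge2d$. They are
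never updated. Let $C_1$ be a large constant, let $C_0$ be large in terms of
$C_1$, and set
\[
p=\lceil C_0\log(nR)\rceil,\qquad \eta=\frac1{C_1p^2},\qquad
w=\frac{\eta d}{100n},\qquad B=8dR,\qquad U=25dR .
\]
Then $wn\le d$, $2^{1-p}\le w$ and $2^p\ge4dp$. Constants hidden by $O(\cdot)$ in
Section~\ref{sec:local} do not depend on $C_0$ or $C_1$.

Row $i$ has a current \emph{offset} $b_i\in[1,B]\cup\{\infty\}$, where $\infty$
means that the row is absent. These offsets define a polytope $Q_b$, which
contains $\B$. A \emph{state} is a pair $Z=(x,E)$ with $E$ invertible and all
slacks $s_i=b_i-a_i^\top x$ positive. For a present row define
\[
v_i=\frac{E^\top a_i}{s_i},\qquad \sigma_i=\|v_i\|^2,\qquad
\tau_i=w+\sigma_i^{p-1},\qquad f_i=w+2\tau_i\sigma_i .
\]
Separating the cases $\sigma_i\le1/2$ and $\sigma_i>1/2$ gives
\begin{equation}\label{eq:tau}
\tau_i\le2w+2\sigma_i^p\le2w+2\tau_i\sigma_i\le2f_i .
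\end{equation}

\begin{definition}[Potential and gradient]
For a present row let
\[
\phi_i=w\log\frac{U}{s_i}+w\sigma_i+\frac{\sigma_i^p}{p},\qquad
\Gamma_i=\big(f_iv_i,\ \tau_iv_iv_i^\top\big).
\]
For an absent row, $\phi_i$, $\Gamma_i$ and $\tau_i$ are zero. Define
\[
F_b(Z)=-\log\det(EE^\top)+\sum_i\phi_i,\qquad
(g,M)=\sum_i\Gamma_i,\qquad G=(g,M-I).
\]
Let $F_b^*=\inf_ZF_b(Z)$ and $\gap(Z)=F_b(Z)-F_b^*$. We call $Z$
\emph{centered} if $\|G\|\le1/(2000p)$.
\end{definition}

Every present row has $s_i\le9dR$, so $\log(U/s_i)\ge1$. Thus $\phi_i$ is
nonnegative and nonincreasing in $b_i$. If $b\le b'$, then every state for $b$
is a state for $b'$, and $F_{b'}\le F_b$.

Replacing $E$ by $EO$, for an orthogonal matrix $O$, does not change $F_b$. It
replaces $G$ by $\mathsf{Rot}_O(G)$, where
$\mathsf{Rot}_O(h,D)=(O^\top h,O^\top DO)$ is an isometry.

For a \emph{direction} $(h,D)$ with $D$ symmetric, we move along the curve
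\begin{equation}\label{eq:curve}
Z(t)=\big(x+tEh,\ Ee^{tD/2}\big).
\end{equation}
Two states are \emph{aligned} if $E^{-1}E'$ is symmetric positive definite. This
relation is symmetric, and aligned states are joined by a curve \eqref{eq:curve}
consisting of states. Any two states can be aligned: if $E^{-1}E'=e^{D/2}O$ is
the polar decomposition, replace $E'$ by $E'O^\top$.

\subsection{Local Analysis}\label{sec:local}

\begin{lemma}[Curvature]\label{lem:curv}
The function $\psi(t)=F_b(Z(t))$ is convex, and
$\psi'(0)=\langle G,(h,D)\rangle$. If $\sigma_i\le2$ for all $i$ and
$\|(h,D)\|=1$, then for $0\le t\le1/(50p)$ the pair $Z(t)$ is a state and
\[
\tfrac1{10}\lambda_{\min}(M)\le\psi''(t)\le25p\,\lambda_{\max}(M).
\]
\end{lemma}

\begin{proof}
Let $\delta_i=v_i^\top h$, so that $s_i(t)=s_i(1-t\delta_i)$. In an eigenbasis of
$D$, with eigenvalues $\lambda_k$,
\[
\sigma_i(t)=\sum_kv_{ik}^2\exp\big(t\lambda_k-2\log(1-t\delta_i)\big).
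\]
At $t=0$ we therefore have
\[
\sigma_i'=\sum_kv_{ik}^2(\lambda_k+2\delta_i),\qquad
\sigma_i''=\sum_kv_{ik}^2\big((\lambda_k+2\delta_i)^2+2\delta_i^2\big).
\]
The determinant term is affine in $t$, with slope $-\tr D$. Hence
$\psi'(0)=-\tr D+\sum_i(w\delta_i+\tau_i\sigma_i')=\langle G,(h,D)\rangle$.
By Cauchy--Schwarz, $(\sigma_i')^2\le\sigma_i\sigma_i''$, and so
\[
\sum_i(w\delta_i^2+\tau_i\sigma_i'')\le\psi''(0)\le
\sum_i(w\delta_i^2+p\tau_i\sigma_i'').
\]
Seen from $Z(t)$, the curve again has the form \eqref{eq:curve}, with direction
$(e^{-tD/2}h,D)$. The lower bound therefore proves convexity everywhere.

The form $(\lambda+2\delta)^2+2\delta^2$ lies between
$\frac14(\lambda^2+\delta^2)$ and $7(\lambda^2+\delta^2)$. Thus $\sigma_i''$ lies
between $\frac14$ and $7$ times $\|Dv_i\|^2+\sigma_i\delta_i^2$. By
\eqref{eq:tau}, $w+\tau_i\sigma_i/4\ge\tau_i/8$. Also
$\sum_i\tau_i(\|Dv_i\|^2+\delta_i^2)=\tr(D^2M)+h^\top Mh$. So at any state with
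all $\sigma_i\le3$, and for any direction,
\begin{equation}\label{eq:hess}
\tfrac18\lambda_{\min}(M)\|(h,D)\|^2\le\psi''(0)\le
22p\,\lambda_{\max}(M)\|(h,D)\|^2 .
\end{equation}

Now assume the hypotheses of the second claim. Then $|\delta_i|\le\sqrt2$, so the
slacks stay positive and $|2\log(1-t\delta_i)|\le3t$. Hence $\sigma_i$ changes by
a factor of at most $e^{4t}$ and $\tau_i$ by at most $e^{4(p-1)t}$. Since
\[
M(t)=e^{tD/2}\Big(\sum_i\frac{\tau_i(t)}{(1-t\delta_i)^2}v_iv_i^\top\Big)e^{tD/2},
\]
the extreme eigenvalues of $M$ change by a factor of at most $e^{4pt}$. The
squared norm of the direction changes by a factor of at most $e^t$. Apply
\eqref{eq:hess} at $Z(t)$ and use $e^{5pt}\le e^{0.1}$.
\end{proof}

\begin{lemma}[Centered states]\label{lem:center}
If $Z$ is centered, then $\tau_i\sigma_i\le2$ and $s_i\ge1/(100d)$ for all
present rows, $\gap(Z)\le10\|G\|^2$, and
\[
x+\tfrac12E\B\subseteq Q_b\subseteq x+60d\,E\B .
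\]
\end{lemma}

\begin{proof}
We have $\frac12I\preceq M\preceq2I$, so $\sigma_i^p\le\tau_i\sigma_i\le2$. In
particular $\sigma_i\le2$, which gives the first inclusion.

Along any unit direction, Lemma~\ref{lem:curv} gives
$\psi(t)\ge\psi(0)-\|G\|t+t^2/40$ for $0\le t\le1/(50p)$. The right side is at
least $\psi(0)-10\|G\|^2$, and at $t=1/(50p)$ it is at least $\psi(0)$. By
convexity, $\psi(t)\ge\psi(0)$ for all larger $t$. Up to rotation every state
lies on such a curve, so the bound on the gap follows.

For the second inclusion, let $x+Eh\in Q_b$, so that
$\delta_i=v_i^\top h\le1$. Since $\sum_if_i\le wn+2\tr M\le5d$,
\[
\sum_if_i|\delta_i|=2\sum_if_i\max\{\delta_i,0\}-g^\top h\le10d+\|h\|/2000 .
\]
Using \eqref{eq:tau} and $|\delta_i|\le\sqrt2\|h\|$,
\[
\tfrac14\|h\|^2\le\tfrac12h^\top Mh\le\sum_if_i\delta_i^2
\le\sqrt2\,\|h\|\,(10d+\|h\|/2000).
\]
This forces $\|h\|\le60d$. Finally $0\in Q_b$, so
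$1\le b_i=s_i+a_i^\top x\le s_i(1+60\sqrt2\,d)$.
\end{proof}

\begin{lemma}[Global bounds]\label{lem:global}
We always have $|F_b^*|=O(d\log(dR))$. If $\gap(Z)\le1$, then $\sigma_i\le2$ for
all $i$, and $\sum_i\tau_i\le10dp$.
\end{lemma}

\begin{proof}
The state $(0,I/2)$ has $s_i\ge1$ and $\sigma_i\le1/4$, so its potential is
$O(d\log(dR))$. For the lower bound, let $\sigma_{(j)}$ belong to the row
$x_j\le R$. Hadamard's inequality gives
$\det(EE^\top)\le\prod_j(2R)^2\sigma_{(j)}$. Since $\sigma^p/p\ge\log\sigma$, we
get $F_b\ge-2d\log(2R)$.

Replacing $E$ by $E/\sqrt2$ adds $d\log2$ to the determinant term and lowers the
rest by at least $\sum_i\sigma_i^p/(2p)$. If $\gap(Z)\le1$, it follows that
$\sum_i\sigma_i^p\le4dp\le2^p$. Now apply \eqref{eq:tau}.
\end{proof}

We write $\Gamma(v)$ and $\tau(v)$ for $\Gamma_i$ and $\tau_i$ as functions of
$v=v_i$.

\begin{lemma}[Changing one row]\label{lem:row}
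If $\|v\|^2,\|v'\|^2\le2$, then $\|\Gamma(v)\|=O(\tau(v))$ and
\begin{equation}\label{eq:lip}
\|\Gamma(v)-\Gamma(v')\|\le O(p)\max\{\tau(v),\tau(v')\}\,\|v-v'\| .
\end{equation}
Suppose that $b_i$ changes at a fixed state, and that $\sigma_i\le2$ at the
smaller of the two offsets. Then the resulting changes satisfy
$\|\Delta\Gamma_i\|\le O(p)\,|\Delta\phi_i|$.
\end{lemma}

\begin{proof}
The map $\Gamma$ is made of the terms $wv$, $2w\|v\|^2v$, $2\|v\|^{2p}v$,
$wvv^\top$ and $\|v\|^{2p-2}vv^\top$. On $\|v\|^2\le2$, each has norm
$O(\tau(v))$ and derivative of norm $O(p\tau(v))$. On a segment, $\tau$ is largest
at an endpoint. This proves the first two claims.

For finite offsets, $dv_i/d\log s_i=-v_i$ and $d\phi_i/d\log s_i=-f_i$. So
$\|d\Gamma_i/d\log s_i\|=O(p\tau_i)=O(pf_i)$, and we integrate. If one offset is
$\infty$, then at the other one
$\|\Gamma_i\|=O(\tau_i)=O(w+\sigma_i^p)=O(p\phi_i)$.
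\end{proof}

\subsection{Grouping Updates into Rounds}\label{sec:rounds}

An update moves one offset to its target through \emph{ticks}. An insertion first
changes $b_i$ from $\infty$ to $B$ and then lowers it. A deletion raises $b_i$ to
$B$ and then sets it to $\infty$. A switch between $B$ and $\infty$ is one tick.
Every other tick changes the current slack by a factor of $e^{\eta/100}$, or by
less if the destination is reached. The \emph{cost} of a tick is the absolute
change of $\phi_i$.

The insertions form one \emph{phase} and the deletions another. Time
$t=0,1,\dots$ counts the completed rounds of the current phase. At each time we
are given an estimate $\Gh$ of $G$, and we run the following round.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Procedure} $\textsc{Round}$
\begin{enumerate}
\item \emph{Descent.} If $\|\Gh\|>4\eta$, move along \eqref{eq:curve} in the
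direction $-\Gh/\|\Gh\|$ for length $\beta=\eta/(100p)$.
\item \emph{Batch.} Otherwise keep $Z$ fixed and perform ticks, starting with the
unfinished update if there is one. Estimate the cost of each tick, and end the
round as soon as the estimates sum to at least $\eta$. Whenever no update is
unfinished and the round has not ended, the current output is $(x,E/2)$ and we
wait for the next update.
\end{enumerate}
\end{minipage}}
\end{center}

When the first deletion arrives, we end the current batch early, obtain its
estimate $\Gh$, and reset the time to $0$.

Initially only the box is present. We take $x=0$ and $E=R\sqrt{\sigma}\,I$, which
gives $g=0$ and $M=2(w\sigma+\sigma^p)I$. Bisection finds $\sigma\in(0,1)$ with
$\|G\|\le\eta$, and we set $\Gh=G$.

An execution is \emph{accurate} as long as $\|\Gh-G\|\le\eta$ whenever $\Gh$ is
used and all cost estimates are within a factor of $1.1$ of the true costs.

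\begin{lemma}[Round invariants]\label{lem:rounds}
In an accurate execution the following hold.
\begin{enumerate}
\item The state is centered throughout each batch, including at its end.
\item At every time $\gap(Z)\le\eta/4$, and the singular values of $E$ lie between
$\Omega(1/d)$ and $O(\sqrt d\,R)$. Each round changes $F_b^*$ by at most $1$.
\item There are at most $T=\Ot(d)$ rounds and $\Ot(n)$ ticks.
\end{enumerate}
\end{lemma}

\begin{proof}
We first bound the cost of a tick made at a centered state. During a tick between
finite offsets, $\tau_i\sigma_i$ grows by a factor of at most $e^{2p\eta/100}$.
So $f_i\le5$ and $\sigma_i\le2$ throughout, and the cost is at most $\eta/20$.
For a switch, the box rows give $\|E\|_F^2\le8dR^2$. At offset $B$ we have
$s_i\ge7dR$, so $\sigma_i\le1/6$ and $\phi_i\le3w\le\eta/20$.

A batch starts with $\|G\|\le5\eta$. By induction over its ticks, its total cost
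is at most $1.1\eta+\eta/20\le2\eta$, and Lemma~\ref{lem:row} gives
$\|G\|=O(p\eta)$. For large $C_1$ this means that the state stays centered and,
by Lemma~\ref{lem:center}, that $\gap(Z)=O(p^2\eta^2)\le\eta/4$.

All ticks of a batch change $F_b(Z)$ in the same direction. A batch that reaches
its budget changes $F_b(Z)$ by at least $\eta/2$, and hence changes $F_b^*$ by at
least $\eta/4$. No batch changes $F_b^*$ by more than $3\eta$. Since $F_b^*$ is
monotone within each phase, Lemma~\ref{lem:global} allows only
$O(d\log(dR)/\eta)$ batches.

In a descent, $\sigma_i\le2$ by Lemma~\ref{lem:global}. Also
$\psi'(0)\le-\|\Gh\|+\eta$ and $\lambda_{\max}(M)\le2+\|\Gh\|$.
Lemma~\ref{lem:curv} gives
\[
\psi(\beta)-\psi(0)\le-\beta(\|\Gh\|-\eta)+\frac{\beta\eta}{8}(2+\|\Gh\|)
\le-2\eta\beta .
\]
So the gap decreases, and at most $1/(8\beta)$ descents follow each batch. This
bounds the number of rounds.

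At a centered state, $\B\subseteq Q_b$ and Lemma~\ref{lem:center} show that all
singular values of $E$ are at least $1/(60d)$. They are at most $\sqrt{8d}\,R$ as
above. The descents after a batch have total length at most $1/8$, so they change
the singular values by a constant factor.

Within a batch, finite slacks lie in $[1/(100d),9dR]$. An update therefore uses
$\Ot(1)$ ticks in each batch that it meets, and there are $O(n+T)$ such pairs of
an update and a batch.
\end{proof}

\subsection{Stability Bounds}

The next inequality holds for states at any distance from each other.

\begin{lemma}[Midpoint inequality]\label{lem:mid}
Let $Z,Z'$ be aligned states for the same offsets $b$. Use primes for quantities
at $Z'$, and let $r_i=(s_i-s_i')/(s_i+s_i')$. Summing over present rows,
\[
F_b(Z)+F_b(Z')-2F_b^*\ \ge\
\sum_i\Big(wr_i^2+\frac{\max\{\tau_i,\tau_i'\}}{8p}\|v_i-v_i'\|^2\Big).
\]
\end{lemma}

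\begin{proof}
Write $E'=Ee^{D/2}$, and let $Z^m=((x+x')/2,\,Ee^{D/4})$. The left side is at
least $F_b(Z)+F_b(Z')-2F_b(Z^m)$, in which the determinant terms cancel. Fix a
row and drop its index. Its logarithmic term contributes
$-w\log(1-r^2)\ge wr^2$.

With $y=E^\top a$ we have $\|e^{D/4}y\|^2=y^\top e^{D/2}y$. Hence the value of
$\sigma$ at $Z^m$ is $(1-r^2)q$, where $q=v^\top v'\ge0$. So the term $w\sigma$
contributes at least $w(\sigma+\sigma'-2q)=w\|v-v'\|^2$.

Let $\mu\ge\nu$ be the norms of $v$ and $v'$. The power term contributes at least
$A/p$, where
\[
A=\mu^{2p}+\nu^{2p}-2q^p=(\mu^p-\nu^p)^2+2\big((\mu\nu)^p-q^p\big).
\]
If $\nu^{p-1}\ge\mu^{p-1}/2$, then
\[
A\ge\mu^{2p-2}(\mu-\nu)^2+2(\mu\nu)^{p-1}(\mu\nu-q)
\ge\tfrac12\mu^{2p-2}\|v-v'\|^2,
\]
because $\|v-v'\|^2=(\mu-\nu)^2+2(\mu\nu-q)$. Otherwise $\nu^p\le\mu^p/2$, and
$A\ge\mu^{2p}/4\ge\frac18\mu^{2p-2}\|v-v'\|^2$, because $q\ge0$. The lemma
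follows since $\max\{\tau,\tau'\}=w+\mu^{2p-2}$.
\end{proof}

\begin{lemma}[Windows]\label{lem:window}
Consider two times of the same phase of an accurate execution, $\ell\ge1$ rounds
apart. Align their states, and use primes for the later one. Let $J$ be the set
of present rows whose offsets did not change between them. Then
\begin{align}
\sum_{i\in J}\min\Big\{1,\
\frac{(a_i^\top(x'-x))^2+\|(E'-E)^\top a_i\|^2}{(s_i')^2}\Big\}
&=O(p\ell/w),\label{eq:move}\\
\sum_{i:\,\tau_i+\tau_i'>0}\frac{\|\Gamma_i'-\Gamma_i\|^2}{\tau_i+\tau_i'}
&=O(p^3\ell).\label{eq:var}
\end{align}
Here the quantities at each time use the offsets of that time.
\end{lemma}

\begin{proof}
Suppose that $b\le b'$. In the other phase, exchange the roles of the two times
in this paragraph and the last. Both $Z$ and $Z'$ are states for $b'$. By
Lemma~\ref{lem:rounds},
\begin{equation}\label{eq:sandwich}
F_{b'}^*\le F_{b'}(Z)\le F_b(Z)\le F_b^*+1\le F_{b'}^*+\ell+1,
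\end{equation}
and $F_{b'}(Z')\le F_{b'}^*+1$. So the sum in Lemma~\ref{lem:mid}, for the
offsets $b'$, is at most $3\ell$.

For $i\in J$ we have $|a_i^\top(x'-x)|=|s_i-s_i'|$. Separating the cases
$s_i\le2s_i'$ and $s_i>2s_i'$ gives $\min\{1,|s_i-s_i'|/s_i'\}\le3|r_i|$. Also
\[
\frac{\|(E'-E)^\top a_i\|}{s_i'}=\Big\|v_i'-\frac{s_i}{s_i'}v_i\Big\|
\le\|v_i'-v_i\|+\sqrt2\,\frac{|s_i-s_i'|}{s_i'} .
\]
Thus each summand of \eqref{eq:move} is $O(r_i^2+\|v_i-v_i'\|^2)$. Since
$\tau_i\ge w$, this proves \eqref{eq:move}.

For \eqref{eq:var}, let $\Gamma_i^\circ$ and $\tau_i^\circ\le\tau_i$ be the values
at state $Z$ with offsets $b'$. By \eqref{eq:lip} and the bound $3\ell$,
\[
\sum_i\frac{\|\Gamma_i'-\Gamma_i^\circ\|^2}{\tau_i+\tau_i'}=O(p^3\ell).
\]
Moreover $\|\Gamma_i^\circ-\Gamma_i\|=O(\tau_i)$. So Lemma~\ref{lem:row} and
\eqref{eq:sandwich} give
\[
\sum_i\frac{\|\Gamma_i^\circ-\Gamma_i\|^2}{\tau_i+\tau_i'}
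\le O(1)\sum_i\|\Gamma_i^\circ-\Gamma_i\|
\le O(p)\big(F_b(Z)-F_{b'}(Z)\big)=O(p\ell).\qedhere
\]
\end{proof}

\section{Adaptive Weight and Gradient Maintenance}\label{sec:ds}

Let $K=\lceil\log_2T\rceil+1$. A \emph{dyadic window} is a pair of times
$(t-2^j,t)$ of one phase, where $2^j$ divides $t>0$. Every interval of times in a
phase splits into at most $2K$ dyadic windows. After each round we first update
the weights and then the gradient estimate. We keep all $\Ot(d)$ past states in
memory.

\subsection{Maintaining the Weights}

To \emph{refresh} a present row, compute $\bar s_i=s_i$ and an estimate
$\bar\rho_i$ of $\|E^\top a_i\|$ within a factor of $e^{1/(100p)}$. Then set
\[
u_i=a_i/\bar s_i,\qquad \bar\tau_i=w+(\bar\rho_i/\bar s_i)^{2p-2}.
\]
For an absent row set $u_i=0$ and $\bar\tau_i=0$. The estimates come from
Lemma~\ref{lem:jl}. After each round we draw a new matrix $S$ and form $SE^\top$
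in time $\Ot(d^2)$, after which a refresh takes time $\Ot(d)$. The vectors $u_i$
are stored in the structure of Lemma~\ref{lem:hh}.

All rows are refreshed at time $0$ of each phase. Let $\theta=1/(1000pK)$. At a
time $t>0$ we do the following.
\begin{enumerate}
\item Refresh the rows whose offsets changed in the last round.
\item For each dyadic window ending at $t$, align its endpoint states $(x,E)$ and
$(x',E')$. Call $\textsc{Query}$ on $(x'-x)/\theta$, and on $2(E'-E)\xi/\theta$
for $O(\log(nR))$ fresh standard Gaussian vectors $\xi$.
\item Refresh all returned rows.
\end{enumerate}

\begin{lemma}\label{lem:weights}
As long as the execution is accurate, whp
$\tau_i/2\le\bar\tau_i\le2\tau_i$ for all rows at all times. There are $\Ot(n)$
refreshes, and the total time is $\Ot(nd+d^{\omega+1})$.
\end{lemma}

\begin{proof}
A standard Gaussian has absolute value at least $1/2$ with probability more than
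$1/2$. So whp every present row that is not returned for a window satisfies
\[
|a_i^\top(x'-x)|\le\theta\bar s_i,\qquad
\big|\,\|E'^\top a_i\|-\|E^\top a_i\|\,\big|
\le\|(E'-E)^\top a_i\|\le\theta\bar s_i .
\]
Alignment does not affect $\|E^\top a_i\|$. Split the time since the last refresh
of row $i$ into at most $2K$ dyadic windows. During this time $b_i$ is constant,
and both $s_i$ and $\|E^\top a_i\|$ change by at most $\bar s_i/(500p)$. Since
$\sigma_i\le2$, we get
\[
\big|\,\|v_i\|-\bar\rho_i/\bar s_i\,\big|\le1/(10p).
\]
If both numbers are at most $1/\sqrt2$, then $\tau_i,\bar\tau_i\in[w,2w]$.
Otherwise their ratio is at most $1+1/(5p)$, and their $(2p-2)$-th powers differ
by a factor of at most $e^{0.4}<2$. This proves the approximation.

\paragraph{Running time.}
One descent changes every slack by a factor of $1\pm O(\beta)$. So
$\bar s_i=\Theta(s_i')$ for all present rows when step~2 begins. Whp every probe
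satisfies $|u_i^\top(E'-E)\xi|\le\Ot(1)\|(E'-E)^\top u_i\|$ for all $i$. Consider
a window of length $\ell$ in which $k$ rows changed their offsets. By
\eqref{eq:move}, each of its queries $h$ has
\[
\sum_i\min\{1,(u_i^\top h)^2\}\le\Ot(\ell n/d)+k .
\]
The windows of one length are disjoint. Over all of them the right side sums to
$\Ot(Tn/d+n+T)=\Ot(n)$, and there are at most $K$ lengths. So the queries return
$\Ot(n)$ rows and take $\Ot(nd)$ time in total. The $O(T)$ alignments take
$\Ot(d^{\omega+1})$ time.
\end{proof}

We also store the pairs $(\bar\tau_i,b_i)$ at the leaves of a balanced binary tree,
with subtree sums of $\bar\tau_i$. Each change copies one root-to-leaf path, so old
versions remain available. For any past time, we can then look up a row or sample
a row with probability proportional to $\bar\tau_i$ in time $O(\log n)$.

\subsection{Maintaining the Gradient}

At a time $t>0$, let $\ell$ be the largest power of two dividing $t$. Let $(x,E)$
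be the state at time $t-\ell$. Write the state at time $t$ as $(x',E'O)$, where
$O$ is orthogonal and $(x',E')$ is aligned with $(x,E)$. In the notation of
Lemma~\ref{lem:window},
\begin{equation}\label{eq:transport}
G^{(t)}=\mathsf{Rot}_O\Big(G^{(t-\ell)}+\sum_i(\Gamma_i'-\Gamma_i)\Big).
\end{equation}
Let $\pi_i=\bar\tau_i^{(t-\ell)}+\bar\tau_i^{(t)}$ and $\Pi=\sum_i\pi_i$. Draw $i$
with probability $\pi_i/\Pi$, and set $Y=(\Pi/\pi_i)(\Gamma_i'-\Gamma_i)$. Using
fresh samples, Lemma~\ref{lem:mean} gives an estimate $\widehat Y$ of
$\mathbb EY$ with error $\eta/(4K)$. We set
\[
\Gh^{(t)}=\mathsf{Rot}_O\big(\Gh^{(t-\ell)}+\widehat Y\big).
\]

\begin{lemma}\label{lem:grad}
If the execution is accurate through round $t$, then whp
$\|\Gh^{(t)}-G^{(t)}\|\le\eta/2$. The estimates take $\Ot(d^{\omega+1})$ time in
total.
\end{lemma}

\begin{proof}
A row with $\pi_i=0$ is absent at both times, so $\mathbb EY$ is the sum in
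\eqref{eq:transport}. Lemmas~\ref{lem:global} and~\ref{lem:weights} give
$\Pi=O(dp)$ and $\pi_i\ge(\tau_i+\tau_i')/2$. By \eqref{eq:var},
\[
\mathbb E\|Y\|^2=\Pi\sum_i\frac{\|\Gamma_i'-\Gamma_i\|^2}{\pi_i}=O(dp^4\ell).
\]
Hence $\Ot(d\ell)$ samples suffice.

Since $\mathsf{Rot}_O$ is an isometry, the error at time $t$ exceeds the error at
time $t-\ell$ by at most $\eta/(4K)$. Passing from $t$ to $t-\ell$ removes a one
from the binary expansion. So at most $2K$ such steps, over the two phases, lead
back to the exact initial gradient.

We process the samples in groups of at most $d$. For one group, all $v_i$ and
$v_i'$ come from two $d\times d$ matrix products and $O(d^2)$ further work. The
weighted sums of $v_iv_i^\top$ and $v_i'v_i'^\top$ take two more products. Thus
time $t$ costs $\Ot(\ell d^\omega)$, and the values of $\ell$ sum to $O(TK)$.
\end{proof}

\section{Implementation and Runtime Analysis}

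\subsection{Maintaining the Rounding}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Run the rounds of Section~\ref{sec:rounds} with the estimates of
Section~\ref{sec:ds}. It remains to estimate the costs of ticks. At the start of
each batch, draw a new sketch $S$ and form $SE^\top$. For each row handled in the
batch, compute $a_i^\top x$ and $\|SE^\top a_i\|$ in time $\Ot(d)$. Use the latter
in place of $\rho=\|E^\top a_i\|$.

The cost of a tick is a combination of $1$, $\rho^2$ and $\rho^{2p}$ with
nonnegative coefficients that we know exactly. So an estimate of $\rho$ within a
factor of $e^{1/(100p)}$ gives the cost within a factor of $e^{0.02}<1.1$.

\paragraph{Adaptivity.}
Fix the adversary's coins and the history before a batch. The output is constant
during the batch. Hence the updates handled in it form a prefix of a fixed
sequence, namely the one that would arrive if the output never changed again.
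This sequence has at most $2n$ updates and is independent of $S$. So
Lemma~\ref{lem:jl} applies to all its rows.

The sketches for refreshes, the Gaussian probes and the gradient samples are
drawn after the quantities that they estimate are fixed. The only randomness kept
across rounds is that of Lemma~\ref{lem:hh}, which allows adaptive use. By
induction over the rounds and a union bound, the execution is accurate whp.

\paragraph{Correctness and time.}
The output is read only during batches, when the state is centered and all
updates are finished. Lemma~\ref{lem:center} then shows that $(x,E/2)$ is the
required rounding. It changes only in descents, hence $\Ot(d)$ times. The batches
take time $\Ot(nd+Td^2)$, the descents take $\Ot(Td^\omega)$, and
Lemmas~\ref{lem:weights} and~\ref{lem:grad} add $\Ot(nd+d^{\omega+1})$.
\end{proof}

\subsection{From Rounding to Linear Programming}

The polytope $P$ may be empty or have no interior. We therefore round a
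homogenized relaxation, which always contains a ball.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa=120(d+1)$ and $\Lambda=\kappa(2R/\delta+1)$. Let
$Q\subseteq\R^{d+1}$ consist of the points $(y,\lambda)$ with
$-1\le\lambda\le\Lambda$ and
\[
\frac{a^\top y-b\lambda}{2R}\le1
\qquad\text{for every inequality $a^\top x\le b$ of $P$, including the box.}
\]
All normals have norm at most $1$, and all offsets lie in $[1,\Lambda]$. Also
$Q\subseteq[-R',R']^{d+1}$ for $R'=R(\Lambda+2)$. An update to $P$ is an update of
the same type to $Q$, so Theorem~\ref{thm:round} applies with $R'$ in place of
$R$. In the decremental setting we begin by inserting all constraints.

Whenever the rounding $(z,E)$ changes, compute the point $(y^*,\lambda^*)$ of
$z+E\B$ with the largest last coordinate. This takes time $O(d^2)$. If
$\lambda^*\ge2R/\delta$, output $y^*/\lambda^*$. This point is $\delta$-feasible
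after each update for which it is held, because $(y^*,\lambda^*)$ lies in the
current $Q$.

Otherwise report that $P$ is empty. To see that this is correct, suppose that
$x\in P$. Then $(\Lambda x,\Lambda)\in Q$. Let $\lambda_0\ge-1$ be the last
coordinate of $z$. The outer inclusion gives
$\Lambda\le\lambda_0+\kappa(\lambda^*-\lambda_0)$, and hence
$\Lambda+1\le\kappa(\lambda^*+1)$. This implies $\lambda^*\ge2R/\delta$.

Finally $\log R'=O(\log(dR/\delta))$, so the time bound follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:opt}]
We have $1\le\OPT\le\sqrt d\,R^2$. For each $\theta_j=(1+\eps/2)^j$ in this range,
run an independent copy of Theorem~\ref{thm:main} with the extra constraint
$c^\top x\ge\theta_j$. Divide this constraint by $\sqrt d\,R$ to fit
\eqref{eq:lp}, and use accuracy $\min\{\delta,\eps/(2\sqrt d\,R)\}$. Output the
point of the largest $j$ that holds one.

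Every copy with $\theta_j\le\OPT$ holds a point. So the output has value at least
$\OPT/(1+\eps/2)-\eps/2\ge(1-\eps)\OPT$. For any one copy, the adversary and the
other copies together form an adaptive adversary. There are $\Ot(1/\eps)$ copies,
and we lower the failure probability of each accordingly.
\end{proof}

\appendix

\section{Proofs of the Preliminary Lemmas}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:hh}]
Let $k=O(\log(nR))$, and draw independent vectors
$\gamma_i\sim\mathcal N(0,I_k/k)$. Build a balanced binary tree on $[n]$. A node
with leaf set $J$ stores the matrix $A_J=\sum_{i\in J}\gamma_iu_i^\top$. Replacing
$u_i$ changes $O(\log n)$ of these matrices, in time $\Ot(d)$.

A query starts at the root. It visits the children of $J$ if
$\|A_Jh\|^2\ge1/2$, and at a leaf it tests $|u_i^\top h|\ge1$ exactly. Suppose
that every $\|A_Jh\|^2$ is within a factor of $2$ of
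$\sum_{i\in J}(u_i^\top h)^2$. Then the returned set is exactly the required one.
Every expanded node has $\sum_{i\in J}\min\{1,(u_i^\top h)^2\}\ge1/4$. The nodes
of one level are disjoint, and a visit costs $\Ot(d)$. This gives the time bound.

For adaptivity, consider the ideal execution in which queries are answered by
brute force. Its operations are independent of the $\gamma_i$. By
Lemma~\ref{lem:jl}, whp the assumption above holds for all nodes and all queries
of that execution. On this event the real execution coincides with the ideal one,
by induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mean}]
By Chebyshev's inequality, each average is within $\alpha/3$ of $\mathbb EY$ with
probability at least $0.9$. Whp more than half of them are. Select an average
that is within $2\alpha/3$ of more than half of the averages. One exists, and any
such average is within $\alpha$ of $\mathbb EY$.
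\end{proof}

\paragraph{Approximate matrix functions.}
Let $\zeta=(nR)^{-C}$ for a large constant $C$. In a descent, we replace
$e^{\beta D/2}$ by a Taylor polynomial of degree $O(\log(1/\zeta))$. This matrix is
symmetric positive definite, so it equals $e^{\beta\widetilde D/2}$ for some
$\widetilde D$ with $\|\widetilde D-D\|_F\le\zeta$. The step is therefore an exact
step in a direction perturbed by $\zeta$. The decrease in
Lemma~\ref{lem:rounds} has room for this.

By Lemma~\ref{lem:rounds}, the matrices whose polar factors we need have singular
values between $1/\poly(dR)$ and $\poly(dR)$. Newton's iteration
$X\leftarrow(X+X^{-\top})/2$ \cite{Hig86} keeps the singular vectors and maps
each singular value $s$ to $(s+1/s)/2$. So it finds the orthogonal factor to error
$\zeta$ with $\Ot(1)$ inversions. The analysis continues to use the exact factor.
The computed one enters only the probes and the gradient estimates.

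The quantities $\|E\|$, $\|E^{-1}\|$, $\|a_i\|/s_i\le\sqrt2\|E^{-1}\|$ and
$\Pi/\pi_i$ are all at most $\poly(nR)$. So whp the inner products $u_i^\top h$
and the estimates $\Gh$ change by at most $\zeta\,\poly(nR)$. The former is
absorbed in the constant detection probability in Lemma~\ref{lem:weights}. The
latter is absorbed in the difference between $\eta/2$ and $\eta$.

\section{Conditional Lower Bounds}\label{sec:lower}

In the Orthogonal Vectors problem we are given sets $X,Y\subseteq\{0,1\}^k$ of
size $N$, and we ask whether $u^\top v=0$ for some $u\in X$ and $v\in Y$. The
Orthogonal Vectors Hypothesis states that no randomized algorithm solves it in
time $N^{2-\gamma}\poly(k)$, for any constant $\gamma>0$. The reductions below are
of a standard type. A lower bound for fully dynamic packing and covering programs
under entry updates appears in \cite{BKS23}.

\begin{lemma}
Assume the Orthogonal Vectors Hypothesis, let $\gamma\in(0,1)$, and let
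$L=\log(nR/\delta)$.
\begin{enumerate}
\item The feasibility problem with $n$ interleaved insertions and deletions cannot
be solved in total time $n^{2-\gamma}\poly(d,L)$.
\item In neither partially dynamic setting can the problem of
Corollary~\ref{cor:opt} be solved in total time
$n\eps^{-1+\gamma}\poly(d,L)+\poly(d,L,1/\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $0\notin X$. Take $\delta=1/(4(k+2))$ and $R=\poly(Nk)$. Start
with the constraints $0\le x_j\le1$ for $j\in[k]$ and $u^\top x\ge1$ for $u\in X$.
For $v\in Y$ let $h_v(x)=\sum_{j:v_j=0}x_j$. If $v$ is orthogonal to no $u\in X$,
then $x=v$ is feasible and $h_v(x)=0$. Otherwise every $\delta$-feasible $x$ has
$h_v(x)\ge1-(k+1)\delta\ge3/4$.

For the first claim, go through all $v\in Y$. Insert $h_v(x)\le0$, read the
answer, and delete the constraint again.

For the second, add a variable $\lambda$ and maximize it. Take a group
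$v_1,\dots,v_q$ of vectors from $Y$, and let $\lambda_t=q+2-t$. At step $t$ insert
\[
\lambda\le\lambda_t\qquad\text{and}\qquad h_{v_t}(x)\le k(\lambda_t-\lambda).
\]
The point $x=(1,\dots,1)$, $\lambda=1$ is always feasible, so $\OPT\ge1$. If $v_t$
is orthogonal to no $u\in X$, then $(v_t,\lambda_t)$ is feasible, since the
earlier constraints have right side at least $k$ there. Otherwise every
$\delta$-feasible point has $\lambda\le\lambda_t-1/(2k)$. Accuracy
$\eps=1/(4k(q+1))$ separates these cases. For deletions, run the same sequence
backwards.

Split $Y$ into groups of size $q=\lceil N^\alpha\rceil$, for a small enough constant
$\alpha>0$. The total time is
$(N/q)\big(Nq^{1-\gamma}+\poly(q)\big)\poly(k,\log N)=N^{2-\Omega(1)}\poly(k)$,
which contradicts the hypothesis.
\end{proof}

\end{document}
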